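# The optimal global linearization theorem for Gevrey circle diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the rotation numbers α for which every Gevrey-s circle diffeomorphism with rotation number α is Gevrey-s conjugate to a rotation. The answer is a new explicit arithmetic condition, strictly stronger than the optimal local one. When it fails, even C¹ linearization fails. The characterization holds in a large family of Braun–Meise–Taylor classes.

## 1. Introduction

Circle diffeomorphisms are written as increasing maps of ℝ with f(x+1)=f(x)+1. Throughout, α is irrational with convergents pₙ/qₙ. By Denjoy's theorem, a smooth f with rotation number α satisfies h∘f=h+α for a circle homeomorphism h, unique up to an additive constant. The *global linearization problem* for a regularity class asks for which α the conjugacy h belongs to the class whenever f does.

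### Known results

The problem is solved in the smooth and analytic classes; see the survey [EFK].

- In $C^\infty$, the optimal condition is the Diophantine one (Herman [He], Yoccoz [Y1]).
- In the analytic class, it is Yoccoz's condition $\mathcal H$. This is strictly stronger than the Brjuno condition, which is optimal for maps close to a rotation [Y2].

In the intermediate Gevrey classes $G^s$, s>1, the known results are perturbative. After work of Gramchev and Yoshino [GY], Bounemoura and Féjoz [BF] proved local linearization when $\sum q_n^{-1/s}\log q_{n+1}<\infty$; see also [LG] for flows. The best result is due to Bounemoura [Bo]. For Gevrey vector fields on tori close to constant ones, he showed that the optimal condition is that of the linearized equation. He conjectured the same for all reasonable non-quasianalytic classes.

To my knowledge, the optimal global condition has not been determined in any class strictly between analytic and smooth.

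### Setting

A *weight* is a continuous increasing function ω:[1,∞)→(0,∞) such that

- **(W1)** log t = o(ω(t));
- **(W2)** $x\mapsto\omega(e^x)$ is convex;
- **(W3)** $\omega(t)/t^\theta$ is nonincreasing for some θ∈(0,1).

Let ‖·‖ denote the supremum norm on ℝ. For c>0 put
$$W_k(c)=\sup_{t\ge1}t^ke^{-c\omega(t)},\qquad \|\varphi\|_c=\sup_{k\ge0}\frac{\|D^k\varphi\|}{W_k(c)}.$$
Let $\mathcal E(\omega)$ consist of the functions with $\|\varphi\|_c<\infty$ for some c. On periodic functions this is the Roumieu class of [BMT].

The weight $t^{1/s}$ gives $G^s$. The weights $(\log(t_0t))^p$, with p>1 and t₀ large, give much larger classes. Condition (W3) excludes quasianalytic classes and weights such as t/log²t, which we do not treat.

Let $\mathcal D_\alpha(\omega)$ be the set of circle diffeomorphisms f with rotation number α and $f-\mathrm{id}\in\mathcal E(\omega)$. Call f *linearizable* if $h-\mathrm{id}$ and $h^{-1}-\mathrm{id}$ belong to $\mathcal E(\omega)$.

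**Definition.** For c>0, a *c-chain* consists of indices n₁<n₂<⋯ and real numbers $X_j\ge1$ tending to infinity such that
$$\frac{q_{n_j+1}}{q_{n_j}}\ge e^{c\omega(X_j)},\tag{C1}$$
$$X_{j+1}\ge e^{c\omega(X_j)}Q_j,\qquad\text{where } Q_j=\frac{q_{n_{j+1}}}{q_{n_j+1}}\ge1.\tag{C2}$$
We write $\alpha\in\mathcal H(\omega)$ if there is no c-chain for any c>0. We write $\alpha\in\mathcal L(\omega)$ if $\log q_{n+1}=o(\omega(q_n))$. For $\omega=t^{1/s}$ these sets are denoted $\mathcal H_s$ and $\mathcal L_s$.

### New results

**Theorem A (global linearization).** *For every weight ω, the following are equivalent:*

1. *$\alpha\in\mathcal H(\omega)$.*
2. *Every $f\in\mathcal D_\alpha(\omega)$ is linearizable.*
3. *Every $f\in\mathcal D_\alpha(\omega)$ is C¹ conjugate to the rotation.*

*Moreover, if $\alpha\notin\mathcal H(\omega)$ and 0<γ≤1, there is $f\in\mathcal D_\alpha(\omega)$ for which $h^{-1}$ is not γ-Hölder.*

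**Theorem B (local linearization).** *We have $\alpha\in\mathcal L(\omega)$ if and only if, for every c>0, all $f\in\mathcal D_\alpha(\omega)$ with $\|f-\mathrm{id}-\alpha\|_c$ sufficiently small are linearizable.*

The condition $\mathcal L(\omega)$ is the solvability condition for the linearized equation. Theorem B therefore confirms Bounemoura's conjecture for circle diffeomorphisms in all our classes. Its Gevrey case is the discrete counterpart of [Bo], and I claim no novelty for that case.

**Theorem C (the arithmetic condition).**

(a) *$\mathcal H(\omega)$ contains all Diophantine numbers and is contained in $\mathcal L(\omega)$.*

(b) *We have $\alpha\in\mathcal H_s$ if and only if, for every m, the sequence*
$$Y_m=1,\qquad Y_{n+1}=Y_n\min\{q_{n+1}/q_n,\ \exp(Y_n^{1/s})\}$$
*satisfies $q_{n+1}/q_n\le\exp(Y_n^{1/s})$ for all large n.*

(c) *If $\log q_{n+1}=O((\log q_n)^b)$ for some b, then $\alpha\in\mathcal H_s$ for all s>1.*

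(d) *For each s>1, some $\alpha\in\mathcal L_s\setminus\mathcal H_s$ belongs to $\mathcal H_t$ for all 1<t<s.*

Thus the local and global conditions differ in every Gevrey class, and the global condition depends on s.

### Method

Rainer and Schindl [RS], following Yamanaka [Ya], prove stability properties of ultradifferentiable classes by using a different analytic majorant for each order of differentiation. This works when the roots of the defining sequence are almost increasing.

We apply that idea to compositions of unbounded length, the iterates $f^j$ with $j\le q_{n+1}$ (§§2–3). It gives a normal form whose bounds in the class do not depend on n. A KAM scheme then either linearizes f or stops at a resonance, and successive resonances form a chain (§§4–5). Conversely, a chain lets us construct long intervals of very small invariant measure (§6).

## 2. Analytic majorants, one order at a time

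By (W3), ω(Bt)≤Bω(t) for B≥1. With (W1) this gives
$$B^kW_k(c)\le W_k(c/B),\qquad W_k(c)\le W_{k+1}(c)\le C_cW_k(c/2).\tag{2.1}$$
We also have
$$\inf_k t^{-k}W_k(c)\le te^{-c\omega(t)}\qquad(t\ge1).\tag{2.2}$$
Indeed, let λ be the right derivative of $x\mapsto c\omega(e^x)$ at log t. By (W2), $u^\lambda e^{-c\omega(u)}$ is maximal at u=t. Now take k=⌊λ⌋.

For k≥1 define $\rho_k(c)=k/W_k(c)^{1/k}$, so that
$$1/\rho_k(c)=\sup_{t\ge1}\,(t/k)\,e^{-c\omega(t)/k}.$$
For j≤k, replacing t by kt/j shows that
$$\rho_k(c)\le\rho_j(c).\tag{2.3}$$
This is the condition on roots used in [RS].

Call a family of formal power series $\sum b_kz^k$ *bounded* if $k!|b_k|\le AW_k(c)$ for all k, with A and c common to the family. By (2.1), it is equivalent to require $|b_0|\le A$ and $|b_k|\le A\rho_k(c)^{-k}$ for k≥1, with possibly different constants.

Boundedness is preserved by derivatives, primitives vanishing at 0, averages and bounded scalar multiples. A function lies in $\mathcal E(\omega)$ exactly when its Taylor series at all points form a bounded family.

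**Lemma 1.**

(a) *For a bounded family there are c and B such that, for every K≥1, the degree K truncations and their first three derivatives are bounded by B on $|z|\le\rho_K(c)/2$.*

(b) *Suppose there are c and B such that, for every K≥1, each member of a family has the same K-jet as a holomorphic function bounded by B on $|z|<\rho_K(c)/B$. Then the family is bounded.*

(c) *Let φ and ψ range over bounded families, with ψ(0)=0. Then the series φ∘ψ form a bounded family. So do the series 1/φ if |φ(0)| is bounded below, and the inverses $\psi^{-1}$ if |ψ′(0)| is bounded below.*

*Proof.* (a) Choose A and c valid for the family and its first three derivatives. By (2.3), the term of degree k≤K is at most $A2^{-k}$ on the disc.

(b) Apply Cauchy's estimate to the coefficient of degree K, and use (2.1).

(c) In each case the K-jet of the result depends only on the K-jets of the data, so we may replace the data by their truncations. Put $\rho=\rho_K(c)\le\rho_1(c)$. The bounds in (a) give a>0, independent of K and of the series, such that the following hold on |z|≤aρ in the respective cases:

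- |ψ|≤ρ/2;
- |φ|≥|φ(0)|/2;
- |ψ′−ψ′(0)|≤|ψ′(0)|/2.

In the last case ψ is injective and its image contains the disc of radius |ψ′(0)|aρ/2. In all three cases (b) applies. ∎

## 3. A uniform normal form

### Classical facts

Put $\alpha_n=|q_n\alpha-p_n|$. Then
$$\frac1{2q_{n+1}}<\alpha_n<\frac1{q_{n+1}},\qquad \operatorname{dist}(l\alpha,\mathbb Z)\ge\alpha_n\quad(0<|l|<q_{n+1}).\tag{3.1}$$

Let f be a smooth circle diffeomorphism with rotation number α and invariant probability measure μ=dh. Call an interval J *Q-wandering* if the intervals $f^i(J)$, 0≤i<Q, have disjoint interiors modulo 1. In that case μ(J)≤1/Q.

Put $f_n=f^{q_n}-p_n$. Let $I_n(x)$ be the interval with endpoints x and $f_n(x)$, let $m_n(x)$ be its length, and put $M_n=\max m_n$. We use the following facts from [He] and [Y1]; see also [EFK, §2]. The constant C depends only on f.

- **(D1)** $I_n(x)$ is $q_{n+1}$-wandering, $\mu(I_n(x))=\alpha_n$, and $M_n\to0$.
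- **(D2)** (Denjoy–Koksma.) If I is an interval of length less than 1, at most $q_n\mu(I)+2$ of any $q_n$ consecutive orbit points lie in I modulo 1.
- **(D3)** (Bounded distortion.) For $0\le j\le q_{n+1}$,
$$C^{-1}\le Df^j(x)\,m_n(x)/m_n(f^jx)\le C.$$
- **(D4)** (Yoccoz.) For $0\le j\le q_{n+1}$,
$$|D\log Df^j(x)|\le CM_n^{1/2}/m_n(x),\qquad |Df_n(x)-1|\le CM_n^{1/2}.$$

In the rest of this section $f\in\mathcal D_\alpha(\omega)$, n is large, and constants depend only on f and ω. Write
$$q=q_{n+1},\quad m=m_n,\quad \Delta=M_n^{-1/4},\quad R(x)=\Delta^2m(x),\quad r(x)=\Delta m(x).$$

**Lemma 2.** *The Taylor series*
$$F_{j,x}(z)=\frac{f^j(x+R(x)z)-f^j(x)}{R(x)\,Df^j(x)}$$
*form a bounded family as n, x and $0\le j\le q_{n+1}$ vary.*

*Proof.* Fix K≥2 and put $x_i=f^i(x)$. Let $T_i$ be the Taylor polynomial of degree K of f at $x_i$, and let S denote the Schwarzian derivative. By Lemma 1(a) and min Df>0, there are constants c, a, B, independent of K, such that
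$$T_i'\ne0,\qquad|ST_i|\le B\qquad\text{on }|\zeta-x_i|\le a\rho_K,$$
where $\rho_K=\rho_K(c)$.

The polynomial $G_j=T_{j-1}\circ\dots\circ T_0$ has the same K-jet at x as $f^j$. We claim that, for a small constant η>0 and all j≤q,
$$0<|G_j'|\le2Df^j(x)\qquad\text{on }|\zeta-x|\le\eta\rho_KR(x).\tag{3.2}$$

This is clear for j=0. Suppose it holds for all i<j. By (D3) and R≤1, on this disc
$$|G_i(\zeta)-x_i|\le2\eta\rho_KR(x)Df^i(x)\le C\eta\rho_KR(x_i)\le a\rho_K.$$
Hence $G_j'\neq0$. The chain rule for S, together with (D3) and (D1), gives
$$|SG_j|\le4B\sum_{i<j}Df^i(x)^2\le\frac{C}{m(x)^2}\sum_{i<q}m(x_i)^2\le\frac{CM_n}{m(x)^2}=\frac C{R(x)^2}.$$

Put $u(z)=R(x)\,(G_j''/G_j')(x+R(x)z)$. By (D4) and the definition of S,
$$|u(0)|\le C_*,\qquad |u'|\le C_*+|u|^2/2\quad\text{on }|z|\le\eta\rho_K,$$
where $C_*$ does not depend on η.

Recall that $\rho_K\le\rho_1$. If $\eta\rho_1(1+2C_*)<1$, a continuity argument along rays gives $|u|\le2C_*$. Thus $|\log(G_j'/Df^j(x))|\le2C_*\eta\rho_1$, which is at most log 2 for small η. This proves (3.2), and Lemma 1(b) finishes the proof. ∎

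**Proposition 3.** *There are constants A, c₀, C with the following property. For each large n there exist P∈(0,4q/Δ] and an increasing diffeomorphism H of ℝ such that*
$$H(x+1)=H(x)+P,\qquad H'\in\mathcal E(\omega),\qquad H'\ge\Delta^3/C,$$
*and*
$$HfH^{-1}(y)=y+P\alpha+\frac{v(y)}q,\qquad\|v\|\le\frac6\Delta,\qquad\|v\|_{c_0}\le A.$$

*Proof.* We use a variant of Herman's averaged conjugacy:
$$U(x)=\int_0^x\frac{dy}{r(y)},\qquad P=U(1),\qquad H=\frac1q\sum_{j=0}^{q-1}U\circ f^j.$$
By (D4), |m′|≤1/2 for large n, so $U(I_n(x))$ has length at most 2/Δ. By (3.1), 2q consecutive intervals of the form $I_n(x)$ cover [0,1]. Hence P≤4q/Δ.

The formula for $HfH^{-1}$ holds with
$$v\circ H=U\circ f^q-U-qP\alpha=(U\circ f_{n+1}-U)+P(p_{n+1}-q\alpha).$$
Each $I_{n+1}(x)$ lies in some $I_n(y)$. Therefore ‖v‖≤2/Δ+P/q≤6/Δ.

It remains to bound derivatives. Since $m=\pm(f_n-\mathrm{id})$ and r=R/Δ,
$$\frac{r(x+r(x)z)}{r(x)}=1\pm\Big[\Delta(Df_n(x)-1)z+Df_n(x)\,\Delta^2\big(F_{q_n,x}(z/\Delta)-z/\Delta\big)\Big].$$
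These series form a bounded family, by (D4), Lemma 2 and $F_{q_n,x}(z)=z+O(z^2)$. Taking reciprocals and primitives shows that the series U(x+r(x)z)−U(x) form a bounded family.

Next, for 0≤j≤q,
$$\frac{f^j(x+r(x)z)-f^j(x)}{r(f^jx)}=\frac{r(x)Df^j(x)}{r(f^jx)}\;\Delta F_{j,x}(z/\Delta).$$
By (D3), these series form a bounded family with linear coefficients in [1/C,C]. By composition, the same holds for
$$U_{j,x}(z)=U(f^j(x+r(x)z))-U(f^jx),$$
and hence for their averages $H_x(z)=H(x+r(x)z)-H(x)$.

In particular $H'\in\mathcal E(\omega)$, since r is bounded below for fixed n, and $H'\ge1/(Cr)\ge\Delta^3/C$. Finally, the Taylor series of v at H(x) is
$$v(H(x))+(U_{q,x}-U_{0,x})\circ H_x^{-1}.$$
By Lemma 1(c), these series form a bounded family as both n and x vary. ∎

## 4. A KAM scheme that stops at the first resonance

We combine Moser's analytic smoothing [Mo], a Newton step of Levi–Moser type [LM], and Rüssmann's estimate for sums of small divisors [Rü]. It is essential that no constant depends on the period P or on q.

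**Proposition 4.** *Given A,c₀>0, there is κ>0 such that for every Γ≥1 there are ε₀,C>0 with the following property. Let $q=q_\nu$ and 0<P≤q. Let*
$$g(y)=y+P\alpha+v(y)/q$$
*be an increasing diffeomorphism with translation number Pα, where v is P-periodic, $\|v\|_{c_0}\le A$ and ‖v‖≤ε₀. Call k≥ν* resonant *if*
$$q_{k+1}/q_k>\Gamma e^{\kappa\omega(q_k/P)}.$$

(i) *If no index is resonant, then g(Φ(y))=Φ(y+Pα) for some Φ such that Φ′≥1/2 and Φ−id is a P-periodic function in $\mathcal E(\omega)$.*

(ii) *If k is the first resonant index, then*
$$\|g^{q_k}-\mathrm{id}-p_kP\|\le Ce^{-\kappa\omega(q_k/P)}.$$

*Proof.* Write τ(z)=z+Pα and $|\varphi|_\sigma=\sup_{|\operatorname{Im}z|<\sigma}|\varphi|$. A P-periodic trigonometric polynomial has *type t* if its frequencies ξ=2πl/P satisfy |ξ|≤t. We use three classical facts (see [DL]).

- (Bernstein.) If T has type t, then $|T|_\sigma\le e^{t\sigma}\|T\|$.
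- (Favard.) For smooth P-periodic φ and t>0, there is T of type t, real if φ is, with $\|\varphi-T\|\le4t^{-k}\|D^k\varphi\|$ for all k≥0.
- (de la Vallée Poussin.) Let $V_N$ be the Fourier multiplier equal to 1 for |ξ|≤N, equal to 0 for |ξ|≥2N, and linear in between. Its norm on bounded functions is at most 3.

**Step 1: parameters.** Put c=c₀/16. Define 1=t₀<t₁<⋯ by
$$K_i:=c\,\omega(t_i)=(3/2)^iK_0,\qquad\text{and put }\sigma_i=K_i/(2t_i).$$
By (W3), $\sigma_{i+1}\le\lambda\sigma_i$ with $\lambda=(3/2)^{1-1/\theta}<1$. By (W1),
$$t_i+\sigma_i^{-1}\le Ce^{K_i/100}.\tag{4.1}$$

Put $N_i=\Lambda t_i$, where Λ≥1 is a constant. Let u be holomorphic and P-periodic on the strip of width $\sigma_i$. On each horizontal line in the strip of width $\sigma_{i+1}$, apply Favard's and Cauchy's inequalities with $k=\lfloor N_i(1-\lambda)\sigma_i/3\rfloor$. We obtain
$$|u-V_{N_i}u|_{\sigma_{i+1}}\le16e^{1-\Lambda(1-\lambda)K_i/6}|u|_{\sigma_i}\le\tfrac1{100}e^{-K_i}|u|_{\sigma_i},\tag{4.2}$$
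once Λ is fixed large enough. Set κ=c/(8Λ), so that
$$\kappa\,\omega(N_i)\le K_i/8.\tag{4.3}$$

**Step 2: smoothing.** By Favard's inequality and (2.2), v can be approximated by type t with error at most $4\min(\varepsilon_0,Ate^{-c_0\omega(t)})$. Taking the geometric mean and using (W1), we find real $T_i$ of type $t_i$, with T₀=0, such that
$$\|v-T_i\|\le\eta e^{-4K_i},\qquad\eta=C\varepsilon_0^{1/2}.$$
Assume η≤1. Bernstein's inequality gives the first bound below. Cauchy's inequality, (4.1) and summation give the second:
$$|T_{i+1}-T_i|_{2\sigma_{i+1}}\le2\eta e^{-5K_i/2},\qquad|T_i''|_{3\sigma_i/2}\le C.\tag{4.4}$$
Put $g_i=\tau+T_i/q$.

**Step 3: induction.** We construct $\Phi_i$, real on ℝ, with $\Phi_i-\mathrm{id}$ holomorphic and P-periodic on the strip of width $\sigma_i$, such that
$$|\Phi_i'-1|_{\sigma_i}\le\tfrac12,\qquad q|E_i|_{\sigma_i}\le\delta e^{-K_i},\qquad\text{where }E_i=g_i\circ\Phi_i-\Phi_i\circ\tau.\tag{4.5}$$
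The small constant δ is chosen below, and the constants C do not depend on δ or η. Start with Φ₀=id and E₀=0. We show that we can pass from i to i+1 provided
$$\text{no resonant index }k\text{ satisfies }q_k/P\le N_i.\tag{4.6}$$

Let k′≥ν be the least index with $q_{k'}>N_iP$. If k′>ν, then k′−1 is not resonant and $q_{k'-1}/q\le q_{k'-1}/P\le N_i$. By (4.1) and (4.3), in all cases
$$q_{k'}/q\le\Gamma N_ie^{K_i/8}\le Ce^{K_i/7}.$$

Put $u=E_i/(\Phi_i'\circ\tau)$ and let ū be its mean. Let w be the trigonometric polynomial of mean zero that solves
$$w\circ\tau-w=V_{N_i}u-\bar u.$$
Only modes with $0<|l|<q_{k'}$ occur. By (3.1), the points lα with $0\le l<q_{k'}$ are $1/(2q_{k'})$-separated modulo 1. Hence
$$\sum_{0<|l|<q_{k'}}|e^{2\pi il\alpha}-1|^{-2}\le Cq_{k'}^2.$$
Cauchy–Schwarz and Parseval on horizontal lines now give
$$|w|_{\sigma_i}\le Cq_{k'}|u|_{\sigma_i}\le C\delta e^{-6K_i/7}.$$

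Set $\Phi_{i+1}=\Phi_i+\Phi_i'w$. Then
$$|\Phi_{i+1}-\Phi_i|_{\sigma_i}+|\Phi_{i+1}'-\Phi_i'|_{\sigma_{i+1}}\le C\delta e^{-K_i/2}.\tag{4.7}$$
For small δ, summing these bounds over the steps gives the first part of (4.5) at i+1. In particular, $\Phi_i$ and $\Phi_{i+1}$ map the strip of width $\sigma_{i+1}$ into the strip of width $3\sigma_{i+1}/2$.

Since $(g_i'\circ\Phi_i)\Phi_i'=E_i'+\Phi_i'\circ\tau$, Taylor's formula gives $E_{i+1}=\bar u\,\Phi_i'\circ\tau+Z$, where
$$Z=(\Phi_i'\circ\tau)(u-V_{N_i}u)+E_i'w+\mathrm{Rem}+(g_{i+1}-g_i)\circ\Phi_{i+1}.$$
By (4.4), the Taylor remainder satisfies |Rem|≤C|w|²/q. Using (4.1), (4.2) and (4.4), we obtain
$$q|Z|_{\sigma_{i+1}}\le(0.03\,\delta+C\delta^2+2\eta)\,e^{-K_{i+1}}.$$

The map $\Phi_{i+1}^{-1}g\Phi_{i+1}$ has translation number Pα, so it agrees with τ at some real point. At that point $q|E_{i+1}|\le\|v-T_{i+1}\|\le\eta e^{-K_{i+1}}$. Hence $q|\bar u|\le2q|Z|_{\sigma_{i+1}}+2\eta e^{-K_{i+1}}$, and
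$$q|E_{i+1}|_{\sigma_{i+1}}\le(0.12\,\delta+C\delta^2+11\eta)\,e^{-K_{i+1}}.$$
Choose δ and then ε₀ so small that the bracket is at most δ and δ+η≤1. This completes the step.

**Step 4: proof of (i).** Condition (4.6) always holds. By (4.7), $\Phi_i$ converges in C¹(ℝ) to some Φ with Φ′≥1/2 and g∘Φ=Φ∘τ.

For |ξ|≥1, the Fourier coefficient of Φ−id at frequency ξ is at most
$$C\sum_ie^{-K_i/2-\sigma_i|\xi|}\le Ce^{-c\omega(|\xi|)/4},$$
because $c\omega(|\xi|)\le K_i(1+|\xi|/t_i)$. By (W1), it follows that $\|\Phi-\mathrm{id}\|_{c/8}<\infty$.

**Step 5: proof of (ii).** Put $X=q_k/P$ and let i be least with $N_i\ge X$. Condition (4.6) holds at all earlier steps, so $\Phi_i$ exists. By (4.5) and Step 2,
$$\|\Phi_i^{-1}g\Phi_i-\tau\|\le2e^{-K_i}/q.$$
Consequently
$$\|g^{q_k}-\mathrm{id}-p_kP\|\le\tfrac32\big(P\alpha_k+2Xe^{-K_i}\big).$$
Since k is resonant, $P\alpha_k\le q_k/q_{k+1}\le e^{-\kappa\omega(X)}$. By (4.3), $K_i\ge8\kappa\omega(X)$. Now (W1) gives (ii). ∎

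## 5. Sufficiency

**Theorem B, sufficiency.** Apply Proposition 4 with ν=0, P=q=1, A=1 and c₀=c. If $\alpha\in\mathcal L(\omega)$, we can choose Γ so that no index is resonant. Then $h=\Phi^{-1}$ is in the class by Lemma 1(c). ∎

**Theorem A, (1)⇒(2).** Suppose $f\in\mathcal D_\alpha(\omega)$ is not linearizable. We construct a chain.

For all large n, Proposition 4 with Γ=1 and ν=n+1 applies to the map $HfH^{-1}$ of Proposition 3. Its constants do not depend on n. If no index were resonant, then $h=P^{-1}\Phi^{-1}\circ H$ would linearize f, by Lemma 1(c). So there is a first resonant index k=k(n)>n.

Put $X(n)=q_k/P$. For large n,
$$\frac{q_{k+1}}{q_k}>e^{\kappa\omega(X(n))},\qquad X(n)\ge\frac14M_n^{-1/4}\frac{q_k}{q_{n+1}},\qquad M_k\le e^{-\kappa\omega(X(n))}.\tag{5.1}$$
The second inequality is the bound on P. The third follows from Proposition 4(ii), because $H^{-1}$ has Lipschitz constant at most $C\Delta^{-3}$, which tends to 0.

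Start from a large n₀ and put $n_{j+1}=k(n_j)$ and $X_{j+1}=X(n_j)$. Since $M_n\to0$, we have $X_j\to\infty$. For j≥1, (5.1) gives
$$q_{n_j+1}/q_{n_j}>e^{\kappa\omega(X_j)},\qquad X_{j+1}\ge\tfrac14e^{\kappa\omega(X_j)/4}Q_j.$$
After finitely many terms are discarded, this is a (κ/5)-chain. Hence $\alpha\notin\mathcal H(\omega)$. ∎

The implication (2)⇒(3) is trivial.

## 6. Necessity

Put C₀=12/(1−θ) and C₁=3+12C₀. Fix ε>0. To a number X we associate
$$K=\varepsilon\omega(X),\qquad N=C_0K,\qquad\ell=N/X,\qquad b=e^{-C_1K}.\tag{6.1}$$
In the next two lemmas X is large, depending only on ω and ε. Specifically, we require
$$K\ge1,\qquad 3b\le\ell<1,\qquad 2e^{-K}W_1(\varepsilon/4)\le1/4.$$
Let I be a closed interval of length ℓ and I₀ its middle third. Supports of periodic functions are understood modulo 1.

**Lemma 5.** *For each set Z⊂I of at most N points, there is a 1-periodic function $\psi_Z\ge0$, supported in the interior of I and vanishing on Z, such that*
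$$\|\psi_Z\|_{\varepsilon/4}\le e^K,\qquad\psi_Z(x)=\prod_{z\in Z}\Big(\frac{x-z}\ell\Big)^2\quad(x\in I_0).$$

*Proof.* Write $W_k=W_k(\varepsilon)$. This sequence is log-convex, so $t_i=W_i/W_{i-1}$ is nondecreasing. Put $L_i=\max(X,t_i)$. If l is the number of i≤k with $t_i\le X$, then
$$L_1\cdots L_k=X^lW_k/W_l\le e^KW_k.\tag{6.2}$$

If $t_i\le t$, then $(et)^ie^{-\varepsilon\omega(et)}\le W_i\le t^i$, so i≤3εω(t). By (W3),
$$\sum_{i\ge1}\frac1{L_i}=\int_X^\infty\frac{\#\{i:t_i\le t\}}{t^2}\,dt\le\frac{3K}{(1-\theta)X}=\frac\ell4.$$

Take the indicator of the interval of length 2ℓ/3 concentric with I. Convolve it with the uniform probability densities on centred intervals of lengths $1/L_i$, i≥1. As in [Hö, Theorem 1.3.5], this gives a smooth χ≥0, supported in the interior of I and equal to 1 on I₀, with $\|D^k\chi\|\le2^kL_1\cdots L_k$.

Let $\psi_Z$ be χ times the displayed product, extended periodically. On I, the k-th derivative of the product is at most $(2N/\ell)^k=(2X)^k$. By Leibniz's rule, (6.2) and (2.1),
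$$\|D^k\psi_Z\|\le4^kL_1\cdots L_k\le e^KW_k(\varepsilon/4).\qquad∎$$

The next lemma creates a long wandering interval without changing the rotation number. It needs no bound on the higher derivatives of f.

**Lemma 6.** *Let f be a smooth circle diffeomorphism with rotation number α and 1/2≤Df≤3/2. Suppose $q_n\mu(I)+2\le N$. Then there is a 1-periodic ψ, supported in the interior of I, such that:*

- *$\|\psi\|_{\varepsilon/4}\le2e^{-K}$;*
- *f+ψ is a diffeomorphism with rotation number α;*
- *some interval J⊂I of length b is $q_{n+1}$-wandering for f+ψ.*

*Proof.* Write $p/q=p_n/q_n$. Assume α>p/q; the other case follows by reversing the orientation of ℝ.

For x∈I₀, let Z(x) be the set of points of I congruent modulo 1 to some $f^{-i}(x)$ with 0≤i<q. By (D2), it has at most N points.

For each z∈I, the function log(ℓ/|x−z|) is nonnegative on I₀, and its mean there is at most 1+log 6<3. Therefore
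$$-\log\psi_{Z(x_2)}(x_1)-\log\psi_{Z(x_1)}(x_2)$$
is a sum of two nonnegative terms, and its mean over I₀×I₀ is at most 12N. Choose (x₁,x₂) where it is at most 12N. Put
$$\psi_1=e^{-2K}\psi_{Z(x_2)},\qquad\psi_2=e^{-2K}\psi_{Z(x_1)},\qquad\beta=e^{-2K-12N}\ge2b.$$
Then $\psi_i(x_i)\ge\beta$ and $\|\psi_i\|_{\varepsilon/4}\le e^{-K}$ for i=1,2. For 0≤t≤1, the map
$$g_t=f+\psi_1-t\psi_2$$
satisfies $1/4\le Dg_t\le2$.

Put $y_i=f^{1-q}(x_i)$. The function ψ₂ vanishes on the orbit segment from y₁ to x₁, and ψ₁ vanishes on the segment from y₂ to x₂. By monotonicity and induction along these segments,
$$g_t^q(y_1)\ge g_t(x_1)\ge f(x_1)+\beta,\qquad g_1^q(y_2)\le f(x_2)-\beta.\tag{6.3}$$

*Case 1: f(x₂)−β≥y₂+p.* Then [f(x₂)−β, f(x₂)] lies in $[y_2+p,f^q(y_2)]$, so it is $q_{n+1}$-wandering for f by (D1). So is its preimage under f, which contains J=[x₂−b,x₂]⊂I. Take ψ=0.

*Case 2: f(x₂)−β<y₂+p.* By (6.3), g₁ has rotation number at most p/q<α. Since g₀≥f, the map g₀ has rotation number at least α. By continuity, some $g_t$ has rotation number α.

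We have $f(x_1)=f^q(y_1)>y_1+p$. So (6.3) gives
$$[g_t(x_1)-\beta,\ g_t(x_1)]\subset[y_1+p,\ g_t^q(y_1)].$$
By (D1), the interval on the left is $q_{n+1}$-wandering for $g_t$. Its preimage under $g_t$ contains J=[x₁−b,x₁]⊂I. Take ψ=ψ₁−tψ₂. ∎

### End of the proof of Theorem A

It suffices to prove the last assertion, since the case γ=1 gives (3)⇒(1).

Let $(n_j,X_j)$ be a c-chain. Choose d≥2/(1−θ) with dγ>1, and put ε=c/(C₁d). Define $K_j,N_j,\ell_j,b_j$ from $X_j$ by (6.1). Then $e^{c\omega(X_j)}=b_j^{-d}$, so the chain inequalities give
$$1/q_{n_j+1}\le b_j^d,\qquad1\le Q_j\le X_{j+1}b_j^d.\tag{6.4}$$
By (W3), $\ell_{j+1}\le CX_{j+1}^{\theta-1}\le Cb_j^2$. Also $\sum e^{-K_j}<\infty$, because eventually $X_{j+1}\ge2X_j$ and $e^{-K_j}\le1/X_j$.

After discarding initial terms, we may assume that every $X_j$ is large enough for Lemma 6, and that
$$\ell_{j+1}\le b_j\le\tfrac1{14},\qquad N_j\ge4,\qquad\sum_j2e^{-K_j}W_1(\varepsilon/4)\le\tfrac16.\tag{6.5}$$
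We construct maps $f_{(j)}\in\mathcal D_\alpha(\omega)$ and nested intervals $J_j$ of length $b_j$, such that $J_j$ is $q_{n_j+1}$-wandering for $f_{(j)}$.

*First map.* We imitate Denjoy's example. Put $J_*=[0,\alpha_{n_1}]$. Choose a positive trigonometric polynomial u with $\int_0^1u=1$ and $\int_{J_*}u\ge1/2$. Set
$$w(y)=\frac17\sum_{i\in\mathbb Z}(3/4)^{|i|}u(y-i\alpha),\qquad\varphi(y)=\int_0^yw,\qquad f_{(1)}(x)=\varphi(\varphi^{-1}(x)+\alpha).$$
This map is real analytic, so it belongs to $\mathcal D_\alpha(\omega)$ by (2.1) and (2.3). Its derivative at φ(y) is w(y+α)/w(y), which lies in [3/4,4/3]. The interval $\varphi(J_*)$ is $q_{n_1+1}$-wandering and has length at least 1/14. Choose J₁ inside it.

*Inductive step.* Let $\mu_j$ be the invariant measure of $f_{(j)}$. The interval $J_j$ has measure at most $1/q_{n_j+1}$. It contains at least $b_j/(2\ell_{j+1})$ intervals of length $\ell_{j+1}$ with disjoint interiors. By (6.4) and (6.5), one of them, I, satisfies
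$$q_{n_{j+1}}\mu_j(I)\le\frac{2\ell_{j+1}Q_j}{b_j}\le2b_jN_{j+1}\le N_{j+1}-2.$$
Lemma 6 gives $f_{(j+1)}$ and $J_{j+1}\subset I$. By (6.5), the derivatives of all these maps stay in [1/2,3/2].

*Limit.* The perturbations are summable in $\|\cdot\|_{\varepsilon/4}$, so the maps converge to some $f\in\mathcal D_\alpha(\omega)$.

The map f agrees with $f_{(j)}$ outside the interior of $J_j$ modulo 1. Hence $f(J_j)=f_{(j)}(J_j)$, and by induction $f^i(J_j)=f_{(j)}^i(J_j)$ for $i<q_{n_j+1}$. Thus $J_j$ is $q_{n_j+1}$-wandering for f. By (6.4),
$$|h(J_j)|=\mu(J_j)\le b_j^d=|J_j|^d.$$
Since $|J_j|\to0$ and dγ>1, the map $h^{-1}$ is not γ-Hölder. ∎

### End of the proof of Theorem B

Suppose $\alpha\notin\mathcal L(\omega)$. By (W1) and (W3), there are c>0 and indices n₁<n₂<⋯ with
$$q_{n_j+1}/q_{n_j}\ge e^{c\omega(2q_{n_j})}.$$
Then $X_j=2q_{n_j}$ defines a c-chain.

Repeat the construction above, but obtain $f_{(1)}$ by applying Lemma 6 to the rotation. This is allowed because $q_{n_1}\ell_1=N_1/2\le N_1-2$. The resulting map f is not linearizable, and
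$$\|f-\mathrm{id}-\alpha\|_{\varepsilon/4}\le\sum_j2e^{-K_j}.$$
Discarding more initial terms makes this sum arbitrarily small, with ε fixed. ∎

## 7. Proof of Theorem C

**(a)** We just saw that every $\alpha\notin\mathcal L(\omega)$ has a chain.

Now let α be Diophantine, so that $q_{n+1}\le q_n^B$ for some B and all large n. Suppose α has a c-chain, and put $x_j=\log X_j$ and $y_j=\log q_{n_j}$. For large j, (W1) and (C2) give
$$x_{j+1}\ge2Bx_j+\log Q_j,\qquad y_{j+1}\le By_j+\log Q_j.$$
Hence $x_{j+1}/y_{j+1}\ge\min(2x_j/y_j,1)$, so eventually $X_j\ge q_{n_j}$. Then (C1) gives $c\omega(q_{n_j})\le B\log q_{n_j}$, contradicting (W1).

**(b)** Suppose that for some m the inequality fails infinitely often, and let n₁<n₂<⋯ be all the indices where it fails. Then $X_j=Y_{n_j}$ satisfies $X_{j+1}=X_je^{\omega(X_j)}Q_j$ and defines a 1-chain.

Conversely, take a c-chain, multiply each $X_j$ by $(c/4)^s$, and discard initial terms. This gives a 2-chain with $1\le X_j\le e^{\omega(X_j)}$. Take m=n₁. Then $Y_{n_j}\le X_j$ by induction, because
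$$Y_{n_{j+1}}\le Y_{n_j}e^{\omega(Y_{n_j})}Q_j\le e^{2\omega(X_j)}Q_j\le X_{j+1}.$$
By (C1), the inequality in (b) fails at every $n_j$.

**(c)** Increasing b, assume that b≥1 and $\log q_{n+1}\le(\log q_n)^b$ for large n. Suppose there is a c-chain, and use the notation of (a). For large j, (C2) gives
$$x_{j+1}\ge x_j^{2b},\qquad y_{j+1}\le y_j^b+x_{j+1}.$$
So $y_j\le x_j^u$ with u>0 implies $y_{j+1}\le x_{j+1}^{u/2+2}$. Eventually $y_j\le x_j^5$. Then (C1) gives $ce^{x_j/s}\le x_j^{5b}$, which is false for large j.

**(d)** Let all partial quotients of α equal 1, except
$$a_{n_j+1}=\big\lceil\exp(q_{n_j}^{1/s}/j)\big\rceil,$$
where the indices are so sparse that $q_{n_{j+1}}\ge\exp(q_{n_j+1})$. Clearly $\alpha\in\mathcal L_s$.

Put $X_j=q_{n_j}/j^s$. Then (C1) holds with c=1, and (C2) holds as soon as $q_{n_j}\ge(j+1)^s$. Hence $\alpha\notin\mathcal H_s$.

Let 1<t<s, and suppose α has a c-chain for the Gevrey-t weight. By (C1), it eventually uses only indices among the $n_j$. At such an index n, (C2) forces the associated value X to be at least $q_n/\log q_n$. But (C1) gives $cX^{1/t}\le q_n^{1/s}+2$. This is impossible for large n, so $\alpha\in\mathcal H_t$. ∎
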